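\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,epigraph}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dd}{d_\infty}
\newcommand{\eps}{\varepsilon}

\title{\bf Walls and non-positive curvature of surface homeomorphism groups}
\author{Claude}
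\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\Homeo_0(S)$ is non-positively curved on the large scale for every closed oriented hyperbolic surface $S$. With respect to the maximal displacement of lifts, this group is an equivariant $1$-Lipschitz retract, up to an additive constant, of the space of all continuous self-maps homotopic to the identity. As applications, we show that it is semihyperbolic, that finite families of balls have the coarse Helly property, and that its Rips complexes at large scales are contractible and satisfy a quadratic isoperimetric inequality. Moreover, for every closed oriented surface, including the torus, $\Homeo_0(S)$ is an absolute coarse Lipschitz retract with contractible asymptotic cones.
\end{abstract}

\tableofcontents

\section{Introduction}

\epigraph{\it Before I built a wall I'd ask to know\\ What I was walling in or walling out}{Robert Frost,\\ \textit{Mending Wall (1914)}}

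Much of what is known about mapping class groups comes from non-positive curvature. Their word metric can be read from curve graphs of subsurfaces \cite{MM00}, and they embed quasi-isometrically in finite products of hyperbolic spaces \cite{BBF15}. Curvature is also visible in the groups themselves. They satisfy a quadratic isoperimetric inequality \cite{Mos95}, they are semihyperbolic \cite{DMS23,HHP23}, and their balls have a coarse Helly property in a suitable metric \cite{HHP23}.

Let $S$ be a connected closed oriented surface. Mann and Rosendal \cite{MR18} showed that the group $\Homeo_0(S)$ of homeomorphisms isotopic to the identity has a canonical quasi-isometry type, represented by the fragmentation metric of any finite cover by discs. Since Bowden, Hensel and Webb introduced the fine curve graph \cite{BHW22}, this group has been studied on the model of mapping class groups. In particular, Jia and Long \cite{JL26} adapted the projection complexes of \cite{BBF15} to it, and pointed out that the resulting spaces do not capture its large-scale geometry.

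There are general obstacles. In positive genus, $\Homeo_0(S)$ contains a quasi-isometrically embedded copy of $C([0,1])$ \cite{MR18}; see \cite{DS26} for related flats in graphs of curves. It therefore has quasi-flats of every dimension and cannot embed quasi-isometrically in a finite product of hyperbolic spaces. By \cite{EMN19}, it does not even embed coarsely in a CAT(0) space. As far as we know, no upper curvature bound and no isoperimetric inequality has been established for this group.

This paper shows that $\Homeo_0(S)$ is nevertheless non-positively curved in each of the three senses above, with the Helly property taken for finite families.

\subsection{Retracting maps onto homeomorphisms}

Suppose that $S=\Gamma\backslash\D$ is hyperbolic, where $\D$ is the hyperbolic plane. Let $\M$ be the set of continuous maps $S\to S$ homotopic to the identity. We identify each of them with its unique lift commuting with $\Gamma$, and set
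\[
\dd(u,v)=\sup_{x\in\D}d\big(u(x),v(x)\big),\qquad |u|=\dd(u,\Id).
\]
On $G=\Homeo_0(S)\subset\M$ this is a right-invariant metric. By a theorem of Militon \cite{Mil14}, it represents the canonical quasi-isometry type.

The geometry of $\M$ is easy, because maps can be interpolated or averaged point by point in $\D$. These operations destroy injectivity. Our main result is that injectivity can be restored at a bounded cost in all mutual distances. \emph{Throughout the introduction, $C$ is one constant depending only on the hyperbolic surface $S$.}

\begin{theorem}\label{thm:main}
There is a map $R\colon\M\to G$ which is the identity on $G$ and satisfies
\[
\dd\big(R(u)f,\,R(v)g\big)\leq \dd(uf,vg)+C
\]
for all $u,v\in\M$ and $f,g\in G$.
\end{theorem}

In particular, $R$ is $1$-Lipschitz and commutes with the right action of $G$, both up to the error $C$. The map $R(u)$ is in general far from $u$, since a map with a deep fold is far from every homeomorphism; see Corollary~\ref{cor:rkc}.

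The proof has two steps. For each half-plane $H\subset\D$, we keep the component of $u^{-1}(H)$ attached to the ideal arc of $H$ and fill in its holes. The half-planes whose filled preimages contain a given point $x$ meet pairwise, and so they single out a point $\varphi_u(x)\in\D$. This removes the large folds of $u$ in a stable way (Section~\ref{sec:walls}). We then show that $\varphi_u$, which need not be continuous, is uniformly close to an equivariant homeomorphism (Section~\ref{sec:straight}). The difficulty is that the preimage of a geodesic can backtrack arbitrarily far. We replace it by the outer boundary of a chain of filled preimages, along which planarity limits backtracking.

Recovering a point from a consistent choice of half-spaces goes back to Sageev \cite{Sag95}; for real hyperbolic spaces, see \cite{CD17}. The principle that a planar map is almost injective when preimages of half-planes have no bounded components underlies the Rad\'o--Kneser--Choquet theorem, Tutte's embedding theorem \cite{Tut63} and the theory of saddle maps \cite{PS19}. We were also guided by the relation between lattices and Helly geometry in \cite{HO21,Hae21}. No subsurface projections are used.

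\subsection{Non-positive curvature}

The first consequence is an analogue of the bicombing of mapping class groups in \cite{HHP23}. It implies that $G$ is semihyperbolic in the sense of \cite{AB95}.

\begin{theorem}\label{thm:comb}
For $f,g\in G$ there are elements $\sigma_t(f,g)\in G$, $t\in[0,1]$, with $\sigma_0(f,g)=f$ and $\sigma_1(f,g)=g$, such that
\begin{enumerate}[label=(\roman*),nosep]
\item $\sigma_t(fk,gk)=\sigma_t(f,g)k$ for all $k\in G$;
\item $\big|\dd(\sigma_s(f,g),\sigma_t(f,g))-|s-t|\,\dd(f,g)\big|\leq 2C$;
\item $\dd(\sigma_t(f,g),\sigma_t(f',g'))\leq(1-t)\,\dd(f,f')+t\,\dd(g,g')+C$.
\end{enumerate}
In particular, every asymptotic cone of $G$ is contractible.
\end{theorem}

The second consequence is a form of coarse injectivity. For mapping class groups one has to construct a new metric \cite{HHP23}. Here the displacement metric already has the property.

\begin{theorem}\label{thm:helly}
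Let $Y$ be a non-empty subset of a metric space $X$. Every $1$-Lipschitz map $\psi\colon Y\to G$ has an extension to $X$ satisfying
\[
\dd\big(\psi(z),\psi(z')\big)\leq 5\,d_X(z,z')+C.
\]
If $Y$ is finite, then $5$ can be replaced by $1$. In particular, if $f_1,\dots,f_n\in G$ and $r_1,\dots,r_n\geq0$ satisfy $\dd(f_i,f_j)\leq r_i+r_j$ for all $i,j$, then some $h\in G$ satisfies $\dd(h,f_i)\leq r_i+C$ for all $i$.
\end{theorem}

The constant does not depend on $n$. We make no claim about the Helly property for infinite families of balls.

Recall that the simplices of the \emph{Rips complex} $P_r(G)$ are the finite subsets of $G$ of diameter at most $r$.

\begin{theorem}\label{thm:rips}
For every $r\geq 8C$, the complex $P_r(G)$ is contractible, and every edge loop of length $n$ in it can be filled by at most $17n^2$ triangles.
\end{theorem}

Thus $G$ is presented by the generators $\{g:|g|\leq r\}$ and the relations of length at most three between them, and the Dehn function of this presentation is at most quadratic.

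\subsection{Displacement and conjugacy}

Militon \cite{Mil14b} proved that, on a compact oriented surface with non-empty boundary other than the disc and the annulus, an element of $\Homeo_0$ whose iterates have sublinear displacement has conjugates arbitrarily close to the identity. Non-positive curvature gives a large-scale statement of this kind for whole subgroups and arbitrary growth rates. A \emph{length function} on a group is a non-negative, symmetric, subadditive function vanishing at the identity.

\begin{theorem}\label{thm:conj}
Let $\ell$ be a length function on a subgroup $\Lambda<G$ such that $|g|\leq\ell(g)$ for all but finitely many $g\in\Lambda$. Then there is $h\in G$ such that
\[
|hgh^{-1}|\leq\ell(g)+C\qquad\text{for all }g\in\Lambda.
\]
In particular, if $F\subset G$ is finite and symmetric and $\lambda(F)=\lim_n\frac1n\max_{g\in F^n}|g|$, then
\[
\lambda(F)\leq\inf_{h\in G}\max_{g\in F}|hgh^{-1}|\leq\lambda(F)+C.
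\]
\end{theorem}

This is an analogue of the Rota--Strang formula for the joint spectral radius \cite{RS60}. Averaging arguments for cocycles of isometries, as in \cite{BN15}, produce an almost invariant continuous map. Theorem~\ref{thm:main} turns such a map into a conjugacy.

\subsection{The torus}

Our proof needs negative curvature of the plane. It still applies to the torus, once we introduce a cone point.

\begin{theorem}\label{thm:torus}
The stabiliser of a point in $\Homeo_0(\T^2)$ has a right-invariant metric for which the inclusion is a quasi-isometry and Theorems~\ref{thm:comb}--\ref{thm:conj} hold.
\end{theorem}

Call a metric space an \emph{absolute coarse Lipschitz retract} if every coarsely Lipschitz map into it, defined on a subset of any metric space, has a coarsely Lipschitz extension to the whole space.

\begin{corollary}\label{cor:all}
For every connected closed oriented surface $S$, the group $\Homeo_0(S)$ with the fragmentation metric is an absolute coarse Lipschitz retract, and all its asymptotic cones are contractible.
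\end{corollary}

Our constant depends on a pants decomposition, and our method stays inside one isotopy class. This leaves the following open.

\begin{question}
Can $C$ be chosen independently of the hyperbolic surface? Is the full group $\Homeo(S)$ semihyperbolic?
\end{question}

\section{Preliminaries}

This section fixes the setting and states the known results that we use.

\subsection{Large-scale geometry}

A map between metric spaces is \emph{coarsely Lipschitz} if, for some $K$, it sends points at distance $t$ to points at distance at most $Kt+K$. Fix a finite cover of $S$ by interiors of closed discs. The \emph{fragmentation length} $\|f\|$ of $f\in\Homeo_0(S)$ is the least number of factors needed to write $f$ as a product of homeomorphisms, each supported in one of these discs. The \emph{fragmentation metric} is $\|fg^{-1}\|$.

\begin{theorem}[\cite{MR18}]\label{thm:MR}
The fragmentation metric is quasi-isometric to the word metric of any sufficiently small symmetric identity neighbourhood. For the sphere it is bounded.
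\end{theorem}

\begin{theorem}[\cite{Mil14}]\label{thm:Mil}
Suppose that $S$ has positive genus, and let $E$ be a fundamental polygon in its universal cover. Then $\|f\|$ and $\diam\,\tilde f(E)$, where $\tilde f$ is a lift of $f\in\Homeo_0(S)$, are each bounded by an affine function of the other.
\end{theorem}

For hyperbolic $S$ one may replace $\diam\,\tilde f(E)$ by $|f|$. Indeed, $\diam\, f(E)\leq\diam\,E+2|f|$. Conversely, take $E$ to contain points $y,\gamma_1y,\gamma_2y$ with $\gamma_1,\gamma_2\in\Gamma$ not commuting. Both $\gamma_i$ move $f(y)$ by at most $\diam\, f(E)$. This bounds the distance from $f(y)$ to both axes, and hence bounds $|f|$, by an affine function of $\diam\, f(E)$. These two theorems serve only to translate our results to the fragmentation metric.

\subsection{Equivariant maps and half-planes}\label{subsec:setting}

In Sections~\ref{sec:walls}--\ref{sec:app}, $\Gamma$ is one of the following cocompact Fuchsian groups.
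\begin{enumerate}[label=(\alph*),nosep]
\item The fundamental group of a closed oriented hyperbolic surface.
\item The orbifold group of a torus with one cone point of angle $\pi$. To obtain this torus, divide a regular right-angled octagon by the half-turn about its centre, and glue opposite sides of the resulting quadrilateral.
\end{enumerate}
Case (b) is needed only for the torus. A point of $\D$ with non-trivial stabiliser is called \emph{singular}; there are none in case (a).

Let $\M$ be the set of continuous maps $\D\to\D$ commuting with $\Gamma$, and let $G\subset\M$ be the group of those that are homeomorphisms. In case (a) this agrees with the introduction, since homotopic homeomorphisms are isotopic \cite{Eps66}. Every $u\in\M$ fixes the singular points and satisfies $|u|<\infty$. It therefore extends continuously to the closed disc $\overline\D$ by the identity on the circle at infinity. We use the notation $\dd$ and $|\cdot|$ for discontinuous maps as well.

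\emph{Half-planes} are open. For a half-plane $H$, we write $\partial H$ for its bounding geodesic, $H^*$ for the opposite half-plane, and $I(H)$ for its open arc at infinity. The \emph{depth} of a point $y$ in $H$ is $d(y,\D\setminus H)$.

\subsection{Plane and surface topology}

Besides the Jordan--Schoenflies theorem, we use the following classical facts. See \cite{Kur68} for the first two, and \cite{Eps66} and \cite[Chapters 1 and 2]{FM12} for the others.
\begin{enumerate}[label=(T\arabic*),itemsep=0pt]
\item\label{T1} If $U\subset\D$ is connected and $Z$ is a component of $\D\setminus U$, then $\D\setminus Z$ is connected.
\item\label{T2} If $\D$ is the union of two closed connected sets, then their intersection is connected.
\item\label{T3} Two pants decompositions of a closed surface which are homotopic curve by curve are ambient isotopic. On a torus with one marked point, two simple closed curves which avoid that point, and are essential and homotopic in the torus, are ambient isotopic relative to the point.
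\item\label{T4} In a pair of pants, a system of three disjoint simple proper arcs joining the three pairs of distinct boundary components is unique up to ambient isotopy. So is a simple proper arc joining the two boundary components of an annulus with one marked point. These isotopies may move points along the boundary.
\end{enumerate}

\section{Walls}\label{sec:walls}

In this section we associate to each $u\in\M$ an equivariant map $\varphi_u\colon\D\to\D$, and show that $u\mapsto\varphi_u$ has the metric properties required of $R$.

\subsection{Filled preimages}

Let $u\in\M$ and let $H$ be a half-plane. The set $u^{-1}(H)\cup I(H)$ is open in $\overline\D$. Hence there is a unique component $U_u(H)$ of $u^{-1}(H)$ such that $U_u(H)\cup I(H)$ is a neighbourhood of $I(H)$. It is disjoint from $U_u(H^*)$.

\begin{definition}
Let $Z_u(H)$ be the component of $\D\setminus U_u(H)$ containing $U_u(H^*)$. The \emph{filled preimage} of $H$ is $W_u(H)=\D\setminus Z_u(H)$. Its frontier $w_u(H)$ in $\D$ is the \emph{wall} of $H$.
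\end{definition}

We omit $u$ from the notation when it is fixed. For $\gamma\in\Gamma$ and $f\in G$, the definition gives
\begin{equation}\label{eq:natural}
W_u(\gamma H)=\gamma W_u(H),\qquad W_{uf}(H)=f^{-1}W_u(H),\qquad W_{\Id}(H)=H.
\end{equation}
The points of depth greater than $|u|$ in $H$ form a connected subset of $u^{-1}(H)$ accumulating on $I(H)$, so they lie in $U(H)\subset W(H)$. Applying this to $H^*$ shows that $W(H)$ lies in the closed $|u|$-neighbourhood of $H$.

\begin{lemma}\label{lem:wall}
The set $W(H)$ is open and connected. The wall $w(H)$ is connected, lies in $u^{-1}(\partial H)$, and accumulates on both endpoints of $\partial H$.
\end{lemma}
\begin{proof}
The set $Z(H)$ is closed, so $W(H)$ is open. It is connected by \ref{T1}, and then $w(H)=\overline{W(H)}\cap Z(H)$ is connected by \ref{T2}. By local connectedness, the frontier of $Z(H)$ lies in that of $U(H)$, which lies in $u^{-1}(\partial H)$. Finally, any half-plane whose ideal arc contains an endpoint of $\partial H$ meets both $U(H)\subset W(H)$ and $U(H^*)\subset Z(H)$. It therefore meets $w(H)$.
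\end{proof}

Filled preimages inherit the pairwise relations between half-planes. Part (iii) below is the reason for filling the holes.

\begin{lemma}\label{lem:W}
Let $u,v\in\M$ and let $H,H'$ be half-planes.
\begin{enumerate}[label=(\roman*),nosep]
\item If $H\subset H'$, then $W_u(H)\subset W_u(H')$.
\item If $H\cap H'=\emptyset$ and $d(H,H')\geq\dd(u,v)$, then $W_u(H)\cap W_v(H')=\emptyset$.
\item If $d(H^*,H'^*)>0$, then $W_u(H)\cup W_u(H')=\D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The connected set $Z(H')$ misses $U(H)\subset U(H')$ and contains $U(H'^*)\subset U(H^*)$. So it lies in $Z(H)$.

(ii) As $H$ and $H'$ are open and disjoint, any point of $H$ is at distance strictly greater than $d(H,H')$ from any point of $H'$. Thus $u^{-1}(H)\cap v^{-1}(H')=\emptyset$. The connected set $U_v(H')$ misses $U_u(H)$, and it meets $U_u(H^*)$ near $I(H')$. So it lies in $Z_u(H)$. Now the connected set $W_u(H)$ misses $U_v(H')$, and it meets $U_v(H'^*)$ near $I(H)$. So it lies in $Z_v(H')$.

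(iii) The geodesic $\partial H$ lies in $H'$, and its endpoints lie in $I(H')$. By Lemma~\ref{lem:wall}, $w(H)$ is a connected subset of $u^{-1}(H')$ accumulating on a point of $I(H')$. Hence $w(H)\subset U(H')$. The connected set $Z(H')$ therefore misses the frontier of $W(H)$. It contains $U(H'^*)\subset U(H)$, so it lies in $W(H)$.
\end{proof}

By (i) and (ii), the wall $w(H)$ misses $W(H')$ whenever $H'$ is disjoint from $\partial H$. We will need a weaker version of this property.

\begin{definition}
Let $\eps>0$. A set $X\subset\D$ \emph{$\eps$-follows} a geodesic $m$ if $X\cap W(H)=\emptyset$ for every half-plane $H$ with $d(H,m)\geq\eps$.
\end{definition}

\begin{lemma}\label{lem:follow}
If $X$ and $X'$ respectively $\eps$-follow geodesics $m$ and $m'$ with $d(m,m')\geq3\eps$, then $X\cap X'=\emptyset$.
\end{lemma}
\begin{proof}
Consider the shortest segment from $m$ to $m'$. Let $H\supset m'$ be the half-plane bounded by the perpendicular to this segment at distance $\eps$ from $m$. Define $H'\supset m$ symmetrically. Then $X$ misses $W(H)$ and $X'$ misses $W(H')$, while $W(H)\cup W(H')=\D$ by Lemma~\ref{lem:W}(iii).
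\end{proof}

\subsection{Positions}

For $x\in\D$, set
\[
\Phi_u(x)=\{y\in\D: d(y,H)\leq1\text{ for every half-plane $H$ with }x\in W_u(H)\}.
\]

\begin{lemma}
The set $\Phi_u(x)$ is non-empty, compact and convex.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the family of closed $1$-neighbourhoods of the half-planes $H$ with $x\in W(H)$. These neighbourhoods are convex. The half-planes meet pairwise by Lemma~\ref{lem:W}(ii). Given three of them, choose a point in each pairwise intersection. Each of the three half-planes contains a side of the resulting triangle. Since hyperbolic triangles have inradius less than $1$, any three members of $\mathcal N$ meet. By Helly's theorem in the Klein model, any finitely many members meet.

For each ideal point $\xi$, there is a half-plane $H$ with $\xi\in I(H^*)$ in which $x$ has depth greater than $|u|$. The corresponding member of $\mathcal N$ misses a neighbourhood of $\xi$. By compactness of the circle, finitely many members of $\mathcal N$ have compact intersection. The lemma follows.
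\end{proof}

Define the \emph{position} $\varphi_u(x)$ to be the circumcentre of $\Phi_u(x)$. It belongs to $\Phi_u(x)$ by convexity. By \eqref{eq:natural}, the map $\varphi_u$ commutes with $\Gamma$, and
\begin{equation}\label{eq:phi}
\varphi_{uf}=\varphi_u f,\qquad \varphi_f=f\qquad(f\in G).
\end{equation}
For the last equality, note that $\Phi_f(x)$ is the closed unit ball about $f(x)$.

\begin{proposition}\label{prop:position}
Let $u,v\in\M$, $x\in\D$, and let $H$ be a half-plane.
\begin{enumerate}[label=(P\arabic*),nosep]
\item\label{P1} If $x\in W_u(H)$, then $d(\varphi_u(x),H)\leq1$.
\item\label{P2} If $\varphi_u(x)$ has depth greater than $1$ in $H$, then $x\in W_u(H)$.
\item\label{P3} If $x\in w_u(H)$, then $d(\varphi_u(x),\partial H)\leq1$.
\item\label{P4} $\dd(\varphi_u,\varphi_v)\leq\dd(u,v)+2$.
\end{enumerate}
\end{proposition}
\begin{proof}
\ref{P1} holds by definition. For \ref{P2}, push $H^*$ slightly towards $\varphi_u(x)$ along the perpendicular from that point to $\partial H$. This gives a half-plane $H'$ with $d(H^*,H'^*)>0$ and $d(\varphi_u(x),H')>1$. Then $x\notin W_u(H')$ by \ref{P1}, so $x\in W_u(H)$ by Lemma~\ref{lem:W}(iii). A point of $w_u(H)$ lies in neither $W_u(H)$ nor $W_u(H^*)$, so \ref{P3} follows from \ref{P2}.

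Suppose that $d(\varphi_u(x),\varphi_v(x))>\dd(u,v)+2$. Using perpendiculars to the segment between these points, choose half-planes $H,H'$ with $d(H,H')>\dd(u,v)$ in which $\varphi_u(x)$ and $\varphi_v(x)$, respectively, have depth greater than $1$. By \ref{P2}, $x\in W_u(H)\cap W_v(H')$. This contradicts Lemma~\ref{lem:W}(ii) and proves \ref{P4}.
\end{proof}

\section{Straightening}\label{sec:straight}

This section proves the following proposition and deduces Theorem~\ref{thm:main} from it.

\begin{proposition}\label{prop:straight}
There is a constant $C_0$, depending only on $\Gamma$, such that for every $u\in\M$ some $h\in G$ satisfies $\dd(h,\varphi_u)\leq C_0$.
\end{proposition}

We construct $h^{-1}$ on a tiling of $\D$, first on the edges and then on the tiles.

\subsection{Tiles}\label{subsec:tiles}

All the choices in this subsection are independent of $u$.

In case (a), fix a geodesic pants decomposition. Each pair of pants has three \emph{seams}, the shortest arcs between distinct boundary components. In case (b), the two pairs of glued sides give two simple closed geodesics meeting once at a right angle. We cut along the first, obtaining an annulus with a cone point, and the second becomes its only seam.

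Orient the cutting curves, and let $\A$ be the family of their oriented lifts. A \emph{region} is a component of $\D\setminus\bigcup\A$. A \emph{rung} of a region $Q$ is a lift of a seam to $\overline Q$. It is the common perpendicular of two boundary lines of $Q$. The rungs cut $\overline Q$ into compact \emph{tiles}, which are right-angled hexagons or octagons. Let $D$ bound the diameters of the tiles and the lengths of the cutting curves. The group $\Gamma$ acts freely on the set of rungs. The stabiliser of $A\in\A$ is generated by a translation $a_A$ in the positive direction.

For a boundary line $A$ of $Q$, the side of $A$ not containing $Q$ is said to be \emph{behind} $A$. A rung $e$ extends to a geodesic $B_e$ by adding two perpendicular rays, behind the two lines that $e$ joins. It follows that $B_e\cap B_{e'}=\emptyset$ for distinct rungs $e,e'$ of the same region. By cocompactness we can choose $0<\eps\leq1$ such that:
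\begin{enumerate}[label=(E\arabic*),nosep]
\item\label{E1} distinct lines of $\A$ are at distance at least $3\eps$;
\item\label{E2} if $e$ is a rung of $Q$ and $A$ is a boundary line of $Q$ disjoint from $e$, then $d(B_e,A)\geq3\eps$.
\end{enumerate}

Let $A\in\A$, with left and right half-planes $A^+$ and $A^-$. Parametrise $A$ by arc length, and let $t_A\colon\D\to\R$ be the coordinate of the nearest-point projection to $A$. This function is $1$-Lipschitz. For $s>0$, let $H(t,s)\subset A^+$ be the half-plane at distance $s$ from $A$ whose common perpendicular with $A$ has its foot at $A(t)$. Choose $\eta>0$ such that the translation length of $a_A$ is an integer multiple of $\eta$, and so small that $H(t,\eps)\subset H(t',\eps/2)$ whenever $|t-t'|\leq\eta$. Define the \emph{chain} of $A$ by
\[
H_k=H(k\eta,s),\qquad k\in\Z,
\]
where $s\in(0,\eps/2]$ is chosen so that no $\partial H_k$ contains a singular point. This excludes only countably many $s$. We make these choices for one line in each $\Gamma$-orbit and translate them. The chains have the following properties:
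\begin{enumerate}[label=(C\arabic*),nosep]
\item\label{C1} $H_k\cap H_{k+1}\neq\emptyset$, and every half-plane $H\subset A^+$ with $d(H,A)\geq\eps$ lies in some $H_k$;
\item\label{C2} there is a constant $b$, independent of $A$ and $k$, with $t_A(\overline{H_k})\subset[k\eta-b,k\eta+b]$.
\end{enumerate}

Consider the countably many geodesics $B_e$ and $\partial H_k$, for all rungs and all chains. None contains a singular point, so their preimages under any $u\in\M$ contain none either. Call $u$ \emph{generic} if it is smooth away from the singular points, is transverse to all these geodesics, and has each crossing point of two of them as a regular value. Away from the singular points, equivariant maps are sections of a smooth bundle with fibre $\D$ over the quotient surface. Smooth approximation and Thom's transversality theorem therefore show that generic maps are dense in $(\M,\dd)$.

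Suppose that $u$ is generic and $\partial H$ is one of these geodesics. Then $u^{-1}(\partial H)$ is a properly embedded $1$-manifold. By Lemma~\ref{lem:wall}, $w(H)$ is one of its components, and is a line joining the endpoints of $\partial H$. The set $W(H)$ is one side of this line.

\subsection{Lines with bounded backtracking}

Fix a generic $u$, and write $\varphi=\varphi_u$. Put $K_1=4b+2$.

\begin{lemma}\label{lem:line}
There are properly embedded lines $L_A$, for $A\in\A$, with $L_{\gamma A}=\gamma L_A$ for all $\gamma\in\Gamma$, such that:
\begin{enumerate}[label=(\roman*),nosep]
\item $L_A$ has the same ideal endpoints as $A$, avoids the singular points, and $\eps$-follows $A$;
\item if $x$ precedes $x'$ on $L_A$, oriented like $A$, then $t_A(\varphi(x))\leq t_A(\varphi(x'))+K_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(H_k)$ be the chain of $A$, and put
\[
V=\bigcup_{k\in\Z}\overline{W(H_k)}.
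\]
This union is locally finite, by \ref{C2} and because $W(H_k)$ lies within $|u|$ of $H_k$. By genericity, the walls $w(H_k)$ cross pairwise transversely. Hence $V$ is a closed subset of $\D$ and a subsurface with piecewise smooth boundary. Its interior is connected: the dense subset $\bigcup_kW(H_k)$ is connected, since consecutive $H_k$ contain the common half-plane $H(k\eta,\eps)$.

Each component of $\partial V$ is a circle or a properly embedded line, and so separates $\D$. The interior of $V$ lies on one side of it, and the other side is a component of $\D\setminus V$. Every component of $\D\setminus V$ arises in this way. The connected open set $W(A^-)$ misses $V$ by Lemma~\ref{lem:W}(ii). Let $L_A$ be the boundary of the component of $\D\setminus V$ that contains $W(A^-)$.

This construction is equivariant. In particular, $L_A$ is $a_A$-invariant, so it is a line with the same endpoints as $A$. The set $V$ lies in its closed left side. The line $L_A$ is contained in $\bigcup_k w(H_k)$, and it misses $W(A^-)$ and all the $W(H_k)$. Together with \ref{C1} and Lemma~\ref{lem:W}(i), this proves (i).

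For (ii), choose $k,j$ with $x\in w(H_k)$ and $x'\in w(H_j)$. By \ref{P3} and \ref{C2},
\[
|t_A(\varphi(x))-k\eta|\leq b+1,\qquad |t_A(\varphi(x'))-j\eta|\leq b+1.
\]
It suffices to show that $(k-j)\eta\leq2b$. Suppose not. Then $\overline{H_k}\cap\overline{H_j}=\emptyset$, so $\overline{W(H_k)}\cap\overline{W(H_j)}=\emptyset$ by Lemmas~\ref{lem:wall} and~\ref{lem:W}(ii). Join $x$ through $W(H_k)$ to a point $\xi_k\in I(H_k)$, and join $x'$ through $W(H_j)$ to a point $\xi_j\in I(H_j)$. These are disjoint paths in the closed disc in $\overline\D$ bounded by $L_A$ and $\overline{I(A^+)}$.

Travel along the boundary of this disc, first along $L_A$ in the positive direction and then back along $I(A^+)$. Since $(k-j)\eta>2b$, we meet the four endpoints in the order $x,x',\xi_k,\xi_j$. The endpoints of the two paths are thus linked, and the paths must meet. This is a contradiction.
\end{proof}

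By Lemma~\ref{lem:follow} and \ref{E1}, the lines $L_A$ are pairwise disjoint. They therefore project to disjoint simple closed curves, homotopic to the respective cutting curves. Lifting an isotopy given by \ref{T3}, we obtain $f\in G$ with $f(A)=L_A$ for all $A\in\A$.

We have no bound on $|f|$, and none is needed. By \eqref{eq:phi}, the conclusion of Proposition~\ref{prop:straight} holds for $u$ if it holds for $uf$, with the same constant. By \eqref{eq:natural}, passing to $uf$ moves all filled preimages and walls by $f^{-1}$. In particular, the walls of the half-planes bounded by the $B_e$ remain lines. \emph{We replace $u$ by $uf$, so that Lemma~\ref{lem:line} holds with $L_A=A$.}

\subsection{Construction of the homeomorphism}

\begin{lemma}\label{lem:rung}
There are homeomorphisms $g_Q\colon\overline Q\to\overline Q$, one for each region, preserving each boundary line with its orientation, such that $g_{\gamma Q}=\gamma g_Q\gamma^{-1}$ for $\gamma\in\Gamma$, and
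\[
d(\varphi(x),e)\leq3\qquad\text{for every rung $e$ of $Q$ and every }x\in g_Q(e).
\]
\end{lemma}
\begin{proof}
Let $e$ be a rung of $Q$ joining $A$ to $A'$, and let $w_e$ be the wall of one of the half-planes bounded by $B_e$. One end of $w_e$ lies behind $A$ and the other lies behind $A'$. So $w_e$ contains an arc $c_e$ from $A$ to $A'$ whose interior lies strictly between these lines. By Lemma~\ref{lem:follow} and \ref{E2}, it meets no other boundary line of $Q$. Thus $c_e$ is a proper arc in $\overline Q$. As $\Gamma$ acts freely on the rungs, we can choose these arcs equivariantly.

For distinct rungs of $Q$ the arcs $c_e\subset u^{-1}(B_e)$ are disjoint, because the geodesics $B_e$ are. Hence they project to disjoint simple arcs in $\overline Q/\Stab(Q)$, joining the same boundary components as the seams. By \ref{T4}, an isotopy carries the seams to these arcs. Let $g_Q$ be the end of its lift starting at the identity. We do this for one region in each orbit and extend by equivariance. The arc $g_Q(e)$ is one of the arcs $c_{e'}$ and joins $A$ to $A'$, so it equals $c_e$.

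Let $x\in c_e$. By \ref{P3}, $d(\varphi(x),B_e)\leq1$. Let $H$ be the half-plane behind $A$ bounded by the perpendicular to $B_e$ at distance $\eps$ from $A$. The connected set $W(H)$ misses $L_A=A$ and accumulates on $I(H)$, so it lies behind $A$. Hence $x\notin W(H)$, and $\varphi(x)$ has depth at most $1$ in $H$ by \ref{P2}. The same holds at $A'$. The projection of $\varphi(x)$ to $B_e$ is therefore within $1+\eps\leq2$ of $e$.
\end{proof}

\begin{lemma}\label{lem:tile}
With $K_2=K_1+3D+7$, we have $d(\varphi g_Q(y),y)\leq K_2$ for all $y\in\overline Q$.
\end{lemma}
\begin{proof}
If $y$ lies on a rung, Lemma~\ref{lem:rung} gives the bound $D+3$.

Suppose that $y$ lies on a boundary line $A$. Choose an endpoint $y_0\in A$ of a rung of $Q$ such that $y\in[y_0,a_Ay_0]$. Then $g_Q(y)$ lies between $g_Q(y_0)$ and $a_Ag_Q(y_0)$. By Lemma~\ref{lem:line}(ii) and equivariance,
\[
-K_1\leq t_A(\varphi g_Q(y))-t_A(\varphi g_Q(y_0))\leq D+K_1.
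\]
We also have $0\leq t_A(y)-t_A(y_0)\leq D$ and $|t_A(\varphi g_Q(y_0))-t_A(y_0)|\leq D+3$. Hence
\[
|t_A(\varphi g_Q(y))-t_A(y)|\leq K_1+2D+3.
\]
Since $g_Q(y)\in L_A$ and $L_A$ $\eps$-follows $A$, \ref{P2} gives $d(\varphi g_Q(y),A)\leq1+\eps\leq2$. Thus $d(\varphi g_Q(y),y)\leq K_1+2D+5$.

Finally, let $y$ lie in a tile $T$. By the previous two cases, $\varphi g_Q(\partial T)$ lies in the ball of radius $K_2-2$ about $y$. If $d(\varphi g_Q(y),y)>K_2$, there is a half-plane $H$, at distance greater than $1$ from this ball, in which $\varphi g_Q(y)$ has depth greater than $1$. By \ref{P1} and \ref{P2}, $W(H)$ meets the compact disc $g_Q(T)$ but misses its boundary. This is impossible, as $W(H)$ is connected and unbounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:straight}]
We first finish the generic case by making the maps $g_Q$ agree along the lines. Let $Q^+$ and $Q^-$ be the regions on the left and right of $A\in\A$, and put
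\[
\beta_A=g_{Q^+}^{-1}\,g_{Q^-}|_A.
\]
This is an increasing homeomorphism of $A\cong\R$ commuting with $a_A$. For $y\in A$, both $y$ and $\beta_A(y)$ are within $K_2$ of $\varphi g_{Q^-}(y)$, by Lemma~\ref{lem:tile}. So $\beta_A$ moves points by at most $2K_2$.

On the left $\eps$-collar of $A$, use the coordinates $t=t_A$ and $s=d(\cdot,A)$, and consider the homeomorphism
\[
(t,s)\longmapsto\big((1-s/\eps)\,\beta_A(t)+(s/\eps)\,t,\ s\big).
\]
It equals $\beta_A$ for $s=0$ and the identity for $s=\eps$. It moves points by at most $2K_2\cosh\eps\leq4K_2$. The collars are disjoint by \ref{E1}. Let $\Psi_Q\colon\overline Q\to\overline Q$ be given by these maps on the left collars contained in $\overline Q$, and by the identity elsewhere.

On $A$, both $g_{Q^+}\Psi_{Q^+}$ and $g_{Q^-}\Psi_{Q^-}$ equal $g_{Q^-}$. The maps $g_Q\Psi_Q$ therefore glue to an element $g\in G$, and $\dd(\varphi g,\Id)\leq5K_2$ by Lemma~\ref{lem:tile}. Then $h=g^{-1}$ satisfies $\dd(h,\varphi)\leq5K_2$.

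For arbitrary $u\in\M$, choose a generic $u'$ with $\dd(u,u')\leq1$. By \ref{P4}, $\dd(\varphi_u,\varphi_{u'})\leq3$. So $C_0=5K_2+3$ works.
\end{proof}

From now on, put $C_1=2C_0+2$ and $C=C_1+5$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each $u\in\M$, choose $R(u)\in G$ within $C_0$ of $\varphi_u$. By \eqref{eq:phi}, we may take $R(f)=f$ for $f\in G$. Also by \eqref{eq:phi}, $R(u)f$ is within $C_0$ of $\varphi_{uf}$. Now \ref{P4} gives
\begin{equation}\label{eq:main}
\dd(R(u)f,R(v)g)\leq\dd(uf,vg)+C_1.\qedhere
\end{equation}
\end{proof}

We also obtain a large-scale version of the Rad\'o--Kneser--Choquet theorem: folds are the only obstruction to being close to a homeomorphism.

\begin{corollary}\label{cor:rkc}
For $u\in\M$, let $\kappa(u)$ be the supremum of the depth of $u(x)$ in $H$, over all half-planes $H$ and all $x\notin U_u(H)$. Then
\[
\tfrac12\kappa(u)\leq\dd(u,G)\leq\kappa(u)+C.
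\]
\end{corollary}
\begin{proof}
Let $f\in G$ and $r=\dd(u,f)$. The points whose $f$-image has depth greater than $r$ in $H$ form a connected subset of $u^{-1}(H)$ accumulating on $I(H)$. They lie in $U_u(H)$, so $\kappa(u)\leq2r$.

If $d(u(x),\varphi_u(x))>\kappa(u)+1$, choose $H$ with $d(\varphi_u(x),H)>1$ in which $u(x)$ has depth greater than $\kappa(u)$. Then $x\in U_u(H)$, contradicting \ref{P1}. Hence $\dd(u,R(u))\leq\kappa(u)+1+C_0$.
\end{proof}

\section{Applications}\label{sec:app}

In this section we make pointwise constructions in $\M$ and transfer them to $G$ by \eqref{eq:main}. Everything holds in both cases (a) and (b).

\subsection{Bicombing}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
For $f,g\in G$ and $x\in\D$, let $t\mapsto m_t(f,g)(x)$ be the constant-speed geodesic from $f(x)$ to $g(x)$, parametrised by $[0,1]$. Then $m_t(f,g)\in\M$ and $m_t(f,g)=m_t(\Id,gf^{-1})f$. Set
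\[
\sigma_t(f,g)=R\big(m_t(\Id,gf^{-1})\big)f.
\]
This has the required endpoints and satisfies (i). By \eqref{eq:main} and convexity of the distance in $\D$,
\begin{equation}\label{eq:comb}
\dd\big(\sigma_s(f,g),\sigma_t(f',g')\big)\leq|s-t|\,\dd(f,g)+(1-t)\,\dd(f,f')+t\,\dd(g,g')+C.
\end{equation}
This gives (iii) and the upper bound in (ii). For $s\leq t$, the lower bound follows by applying the triangle inequality to $f,\sigma_s(f,g),\sigma_t(f,g),g$.

In an asymptotic cone the constant in \eqref{eq:comb} disappears. Thus $\sigma$ induces a continuous map there, and $(y,t)\mapsto\sigma_t(o,y)$ contracts the cone to any chosen point $o$.
\end{proof}

\subsection{Weighted centres}

To a non-empty family of points $y_i\in\D$ with weights $r_i\geq0$, associate the function
\[
F(y)=\sup_i e^{-r_i}\cosh d(y,y_i).
\]
If $F$ is finite at one point, then it is finite everywhere, continuous and proper. We call such a family \emph{admissible}.

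\begin{lemma}\label{lem:centre}
For an admissible family, $F$ has a unique minimum point, called its \emph{centre}. Moreover:
\begin{enumerate}[label=(\roman*),nosep]
\item if two admissible families satisfy $d(y_i,y_i')+|r_i-r_i'|\leq t$ for all $i$, then their centres satisfy $\cosh d(c,c')\leq e^t$, and in particular $d(c,c')\leq t+\log2$;
\item if $r_j=0$ and $d(y_i,y_j)\leq r_i$ for all $i$, then the centre is $y_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be a minimum point and let $\rho=d(c,y)>0$. Along a unit-speed geodesic, each function $\cosh d(\cdot,y_i)$ equals its second derivative. So for the point $c_s\in[c,y]$ at distance $s$ from $c$,
\[
F(c)\leq F(c_s)\leq\frac{\sinh(\rho-s)F(c)+\sinh(s)F(y)}{\sinh\rho}.
\]
Solving for $F(y)$ and letting $s\to0$ gives $F(y)\geq F(c)\cosh d(c,y)$. This proves uniqueness.

In (i), we have $e^{-t}F\leq F'\leq e^tF$, where $F'$ is the function of the second family. Hence
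\[
\cosh^2d(c,c')\leq\frac{F(c')}{F(c)}\cdot\frac{F'(c)}{F'(c')}\leq e^{2t}.
\]
In (ii), $F(y_j)=1$ and $F\geq\cosh d(\cdot,y_j)$.
\end{proof}

Let $\mathcal B$ be the set of maps $v\colon\D\to\D$, not necessarily continuous, which commute with $\Gamma$ and satisfy $|v|<\infty$. The next lemma adapts Lindenstrauss's retraction of bounded functions onto uniformly continuous ones \cite{Lin64}.

\begin{lemma}\label{lem:smooth}
There is a map $P\colon\mathcal B\to\M$, equal to the identity on $\M$, such that $\dd(Pv,Pv')\leq5\,\dd(v,v')+\log2$.
\end{lemma}
\begin{proof}
For $t\geq0$, the quantity $\sup\{d(v(x),v(x')):d(x,x')\leq t\}$ is at most $t+2|v|$. Let $\omega_v$ be its least concave majorant. Put $\mu_v(t)=\omega_v(t)-\omega_v(0^+)$ for $t>0$, and $\mu_v(0)=0$. The function $\mu_v$ is continuous, non-decreasing and concave, hence subadditive. We have $|\omega_v-\omega_{v'}|\leq2\,\dd(v,v')$, and so $|\mu_v-\mu_{v'}|\leq4\,\dd(v,v')$.

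Let $Pv(x)$ be the centre of the points $v(x')$, $x'\in\D$, with weights $\mu_v(d(x,x'))$. This family is admissible, since $F(v(x))\leq e^{\omega_v(0^+)}$. The map $Pv$ commutes with $\Gamma$. By Lemma~\ref{lem:centre}(i),
\[
\cosh d(Pv(x_1),Pv(x_2))\leq e^{\mu_v(d(x_1,x_2))},
\]
so $Pv$ is continuous. The same lemma gives the required inequality. Finally, if $v\in\M$, then $v$ is uniformly continuous by cocompactness. Thus $\omega_v(0^+)=0$, and $Pv=v$ by Lemma~\ref{lem:centre}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:helly}]
For $z\in X$ and $x\in\D$, let $v_z(x)$ be the centre of the points $\psi(y)(x)$, $y\in Y$, with weights $d_X(z,y)$. This family is admissible, since $F(\psi(y_0)(x))\leq e^{d_X(z,y_0)}$ for any $y_0\in Y$. By Lemma~\ref{lem:centre}, $v_y=\psi(y)$ for $y\in Y$, and
\[
\dd(v_z,v_{z'})\leq d_X(z,z')+\log2.
\]
In particular, $v_z\in\mathcal B$. The map $z\mapsto R(Pv_z)$ is the required extension, as $6\log2<5$. If $Y$ is finite, then each $v_z$ is continuous by Lemma~\ref{lem:centre}(i), and we use $z\mapsto R(v_z)$ instead.

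For the last statement, embed $Y=\{f_1,\dots,f_n\}$ isometrically in $X=(\R^n,\|\cdot\|_\infty)$. The balls of radius $r_i$ about $f_i$ in $X$ are cubes which meet pairwise, so they have a common point $z$. Extend the inclusion $Y\to G$ to $X$, and let $h$ be the image of $z$.
\end{proof}

\subsection{Rips complexes}

\begin{proof}[Proof of Theorem~\ref{thm:rips}]
By Whitehead's theorem, contractibility follows if the inclusion of each finite subcomplex $K$ is null-homotopic. Embed the vertex set $Y$ of $K$ isometrically in $X=(\R^Y,\|\cdot\|_\infty)$. Extend the inclusion $Y\to G$ to $\psi\colon X\to G$ by Theorem~\ref{thm:helly}, with multiplicative constant $1$. Triangulate $X$ by simplices of diameter at most $1$. Since $1+C\leq r$, the values of $\psi$ at the vertices define a simplicial map $\Psi\colon X\to P_r(G)$.

For each simplex $\tau$ of $K$, choose $z_\tau\in X$ within $r/2$ of all its vertices. Let $j\colon K\to X$ send the barycentre of $\tau$ to $z_\tau$ and be affine on the barycentric subdivision. Write points of $K$ in barycentric coordinates $p=(p_y)_{y\in Y}$. If $p_y$ is a maximal coordinate, then $j(p)$ is a convex combination of points $z_\tau$ with $y\in\tau$, so $\|j(p)-y\|_\infty\leq r/2$. By uniform continuity, there is $\delta>0$ such that
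\[
p_y>\max_{y'}p_{y'}-\delta\quad\Longrightarrow\quad\|j(p)-y\|_\infty\leq r/2+1.
\]
Let $q(p)\in K$ have coordinates proportional to $\max\{0,\,p_y-\max_{y'}p_{y'}+\delta\}$. The map $q$ is linearly homotopic to the identity of $K$.

Let $y$ be a vertex of the smallest simplex containing $q(p)$, and let $z$ be a vertex of the smallest simplex containing $j(p)$. Then $\dd(y,\psi(z))\leq r/2+2+C\leq r$. So $q(p)$ and $\Psi j(p)$ lie in a common simplex of $P_r(G)$. The inclusion of $K$ is therefore homotopic to $\Psi j$, which factors through the contractible space $X$.

Now let $g_0,\dots,g_n=g_0$ be an edge loop. Put $x_{2i}=g_i$ and $x_{2i+1}=\sigma_{1/2}(g_i,g_{i+1})$. By \eqref{eq:comb}, consecutive $x_i$ are at distance at most $r/2+C\leq r$. The two loops thus differ by $n$ triangles, and $\dd(g_0,x_i)\leq nr$ for all $i$. Consider the grid
\[
x_{i,k}=\sigma_{k/(4n)}(g_0,x_i),\qquad 0\leq i\leq 2n,\quad 0\leq k\leq4n.
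\]
One side of the grid is the loop $(x_i)$, and the other three sides are constant. By \eqref{eq:comb}, the corners of each of its $8n^2$ squares are at mutual distance at most $r/4+(r/2+C)+C\leq r$. This gives a filling by $16n^2+n$ triangles.
\end{proof}

\subsection{Conjugacy}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Let $u(x)$ be the centre of the points $k(x)$, $k\in\Lambda$, with weights $\ell(k)$. If $|k|\leq\ell(k)$, then
\[
e^{-\ell(k)}\cosh d(y,k(x))\leq\cosh d(y,x),
\]
and the right-hand side is the term of the identity. So only the identity and the finitely many exceptional elements matter in the supremum defining $F$. Hence the family is admissible, and $u\in\M$ by Lemma~\ref{lem:centre}(i).

For $g\in\Lambda$, the point $u(g(x))$ is the centre of the same points $k(x)$ with weights $\ell(kg^{-1})$. These differ from the original weights by at most $\ell(g)$, so $\dd(ug,u)\leq\ell(g)+\log2$. For $h=R(u)$, inequality \eqref{eq:main} gives
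\[
|hgh^{-1}|=\dd(hg,h)\leq\ell(g)+C.
\]

The limit $\lambda(F)$ exists by subadditivity. It is invariant under conjugation and at most $\max_{g\in F}|g|$, which gives the lower bound. For the upper bound, apply the first part to $\Lambda=\langle F\rangle$, with $\ell$ equal to $\lambda(F)+\delta$ times the word length, and let $\delta\to0$.
\end{proof}

\section{The torus}

In this last section, $\Gamma$ is the group of case (b) in Section~\ref{subsec:setting}. We identify the surface $\Gamma\backslash\D$ with $\T^2=\R^2/\Z^2$ so that the cone point is $0$. Each $g\in G$ descends to a homeomorphism $\bar g$ of $\T^2$ fixing $0$. Since the results of Section~\ref{sec:app} hold for $(G,\dd)$, Theorem~\ref{thm:torus} follows from the next proposition.

\begin{proposition}\label{prop:torus}
The map $g\mapsto\bar g$ is an isomorphism from $G$ onto the stabiliser of $0$ in $\Homeo_0(\T^2)$. It is a quasi-isometry from $(G,\dd)$ to $\Homeo_0(\T^2)$ with the fragmentation metric.
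\end{proposition}
\begin{proof}
The homomorphism is injective because $\Gamma$ has trivial centre. Lift the branched covering $\D\to\T^2$ to a map $\pi\colon\D\to\R^2$. This map is continuous, surjective, and equivariant with respect to a surjection $\Gamma\to\Z^2$. By cocompactness it is coarsely Lipschitz. For $g\in G$, there is a lift $\hat g$ of $\bar g$ to $\R^2$ with $\hat g\pi=\pi g$. It commutes with $\Z^2$, so $\bar g\in\Homeo_0(\T^2)$. Its maximal displacement is bounded by an affine function of $|g|$. By Theorem~\ref{thm:Mil}, so is $\|\bar g\|$.

For the converse, use the flat metric on $\T^2$. Choose $\delta>0$ such that each component of the preimage in $\D$ of a ball of radius $2\delta$ has diameter at most $1$. This is possible because $\T^2$ is compact and the branching is finite. The group $\Homeo_0(\T^2)$ is locally contractible \cite{EK71}. So there is $\delta'>0$ such that each element of
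\[
N=\{f:\textstyle\sup_xd(f(x),x)<\delta'\}
\]
is joined to the identity by an isotopy moving points by less than $\delta$. The set $N$ is symmetric and invariant under conjugation by translations. We may assume that Theorem~\ref{thm:MR} applies to it.

For $f\in\Homeo_0(\T^2)$, put $f^\circ=f-f(0)$. If $f\in N$, applying this correction along the isotopy gives an isotopy from $\Id$ to $f^\circ$ which fixes $0$ and moves points by less than $2\delta$. Lifting it to $\D$ shows that $f^\circ=\bar g$ for some $g\in G$ with $|g|\leq1$.

For any $f$ and $k$ we have $(fk)^\circ=(\tau^{-1}f\tau)^\circ k^\circ$, where $\tau$ is the translation by $k(0)$. By induction, if $f\in N^n$, then $f^\circ=\bar g$ for some $g\in G$ with $|g|\leq n$. When $f(0)=0$, we have $f^\circ=f$. So the image of $G$ is the whole stabiliser, and $|g|$ is bounded by an affine function of $\|\bar g\|$, by Theorem~\ref{thm:MR}. Both metrics are right-invariant, so $g\mapsto\bar g$ is a quasi-isometric embedding. Finally, the translations form a compact, hence bounded, set. Every $f$ is therefore uniformly close to $f^\circ$.
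\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:all}]
For the sphere the group is bounded, and both statements are clear. In positive genus, $\Homeo_0(S)$ is quasi-isometric to $(G,\dd)$, by Theorem~\ref{thm:Mil} or Proposition~\ref{prop:torus}. Both properties are invariant under quasi-isometry, so it suffices to check them for $G$.

The asymptotic cones of $G$ are contractible by Theorem~\ref{thm:comb}. Let $\psi\colon Y\to G$ be coarsely Lipschitz with constant $K>0$, where $Y\subset X$. Give $X$ the new metric in which distinct points $z,z'$ are at distance $Kd_X(z,z')+K$. Then $\psi$ is $1$-Lipschitz, and the extension given by Theorem~\ref{thm:helly} is coarsely Lipschitz for $d_X$.
\end{proof}

\end{document}
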